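\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\Scal}{\operatorname{Scal}}

\begin{document}
\title{Instability of the Haskins--Nordstr\"om Shrinkers under the Laplacian Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the asymptotically conical shrinking Laplacian solitons of Haskins and Nordstr\"om on $\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$ are dynamically unstable. We exhibit an explicit linear functional on compactly supported invariant perturbations whose sign determines the singularity. For one sign, arbitrarily small perturbations develop Type II singularities, with scalar curvature of size at least $(T-t)^{-2}$. For the other sign, the rescaled flow converges to the shrinker, but only at a logarithmic rate.
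\end{abstract}
\maketitle

\noindent Table of Contents\\
1. Introduction\\
2. Invariant closed $G_2$-structures\\
3. The gauge fixed flow and its linearization\\
4. Differential identities\\
5. Solutions of positive and negative type\\
6. Type II singularities\\
7. Convergence to the shrinker

\section{Introduction}

Bryant's Laplacian flow [B]
\begin{equation}\label{flow}
\frac{\p\varphi}{\p t}=\Delta_\varphi\varphi
\end{equation}
is designed to deform closed $G_2$-structures to torsion-free ones. On compact manifolds it has short time solutions [BX], and torsion-free $G_2$-structures are dynamically stable [LW2], [LL]. For general initial data one has to understand singularities, and the first candidates for singularity models are the shrinking solitons. A singularity at time $T$ is said to be of \emph{Type I} if $(T-t)\sup|Rm|$ is bounded, and of \emph{Type II} otherwise.

There are no compact shrinkers [L], [LW1]. Homogeneous ones were found by Lauret [La]. Haskins and Nordstr\"om [HN] discovered explicit complete asymptotically conical shrinkers on
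\[
M=\Lambda^2_-X,\qquad X=S^4\ \text{ or }\ \mathbb{CP}^2,
\]
in which the coassociative zero section contracts to a point. See [HKP] and [HJN] for further results on these solitons. They are natural counterparts of the Ricci shrinker of Feldman, Ilmanen and Knopf [FIK], which arises as a singularity model of $U(2)$-invariant K\"ahler-Ricci flows [M] and is linearly stable [NO].

This raises the question whether the Haskins--Nordstr\"om shrinkers are \emph{dynamically stable}. By this we mean that every sufficiently small, compactly supported, exact perturbation develops a Type I singularity modelled on the shrinker. The papers [HN], [HKP] and [HJN] concern solitons, and we know of no earlier result on the flow near these shrinkers. We answer the question in the negative, and describe what happens instead.

Let $r$ denote the fiber norm and $\Theta$ the tautological 2-form on $M$, normalized as in Section 2. There we define a closed 3-form $\varphi_0$, and set
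\[
\varphi_u=\varphi_0+d(u\Theta)
\]
for smooth even functions $u=u(r)$. The shrinkers correspond to the positive constants $u$. Up to diffeomorphisms, the flow starting at $\varphi_1$ is $\varphi_{1-3t/2}$. For a smooth even function $v$ with compact support we set
\begin{equation}\label{I}
I(v)=\int_0^\infty v'(r)\,r^5e^{-3r^2/8}\,dr .
\end{equation}
Our results are the following three theorems. The solutions which occur in them are constructed in Section 3. They are complete, and have bounded curvature on compact time intervals.

\begin{theo}\label{linear}
After a gauge fixing, the linearization of the Laplacian flow along the shrinker, acting on the forms $d(w\Theta)$, is the heat equation for radial functions $w$ on $\R^5$. In similarity variables its eigenvalues are $1,0,-1,-2,\dots$. The eigenvalue $1$ comes from translation in time.
\end{theo}

\begin{theo}\label{unstable}
Assume that
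\begin{itemize}
\item[(a)] $u_0=1+\epsilon v$, where $I(v)<0$ and $\epsilon>0$ is sufficiently small, or
\item[(b)] $\varphi_{u_0}$ is a $G_2$-structure, and $u_0$ is nonincreasing on $[0,\infty)$, nonconstant, and constant for large $r$.
\end{itemize}
Then the Laplacian flow starting at $\varphi_{u_0}$ becomes singular at a finite time $T$, and there is a constant $c>0$ such that
\begin{equation}\label{rate}
\sup_M|\Scal(\cdot,t)|\ge\frac{c}{(T-t)^2}
\end{equation}
for all $t$ near $T$. Thus the singularity is of Type II, and both Haskins--Nordstr\"om shrinkers are dynamically unstable.
\end{theo}

\begin{theo}\label{stable}
Let $u_0=1+\epsilon v$, where $I(v)>0$ and $\epsilon>0$ is sufficiently small. Then the Laplacian flow $\varphi(t)$ starting at $\varphi_{u_0}$ has a Type I singularity at a finite time $T$. Modulo diffeomorphisms, $(T-t)^{-3/2}\varphi(t)$ converges smoothly on compact sets to the shrinker $\varphi_{3/2}$. If $\mu(t)g_X$ denotes the induced metric of the zero section, then there are positive constants $c,C$ such that for $t$ near $T$
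\begin{equation}\label{lograte}
\frac{c}{|\log(T-t)|}\le\frac32-\frac{\mu(t)}{T-t}\le\frac{C}{|\log(T-t)|}.
\end{equation}
\end{theo}

In particular, whenever $I(v)\ne0$, exactly one of the two $G_2$-structures $\varphi_1\pm\epsilon\,d(v\Theta)$ develops a Type II singularity for small $\epsilon$. Note that Theorem \ref{stable} deals with invariant perturbations only. We make no claim about the convergence of non-invariant perturbations, or about compact manifolds. We now describe the ideas behind the proofs.

\medskip
\noindent{\bf The gauge and the neutral mode}

We choose the radial coordinate so that the balls in the fibers of $M$ have their Euclidean volume. In this gauge the invariant Laplacian flow becomes a single strictly parabolic equation, which is regular at the zero section if it is regarded as an equation on $\R^5$. All terms of its linearization which involve the size of the zero section cancel. This yields Theorem \ref{linear}, and shows that stability is decided by the nonlinear behavior of a neutral mode.

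Logarithmic convergence caused by a neutral mode is familiar from the semilinear heat equation [FK] and from Ricci flow neckpinches [AK]. There the neutral mode is unbounded, and its sign near the first singular point is forced. Here it is a bounded 3-form, which changes the asymptotic cone, and both signs occur.

\medskip
\noindent{\bf The isoperimetric deficit of the fibers}

The fibers of the shrinker are flat. We measure the deviation from the shrinker by a suitably weighted isoperimetric deficit $W$ of the balls in the fibers. The central identity of this paper, Lemma \ref{Wlemma}, states that $W$ satisfies a heat equation on $\R^7$ without first order terms, and with a reaction term which is quadratic in $W$. The reaction drives a small negative $W$ slowly to zero, and a positive $W$ to infinity.

Isoperimetric quantities were used in the Ricci flow by Hamilton [H], and maximum principles for scale invariant ratios were used by Appleton [A] to produce Type II singularities of cohomogeneity one Ricci flows. In our situation the identity for $W$ follows the solution from a small neighborhood of the shrinker all the way to the singular time. It implies that the fiber spheres keep a definite size while the base collapses, and this leads to (\ref{rate}). The same rate occurs for the Ricci flow on $\R^2$ [DH].

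\medskip
In Section 2 we put invariant closed $G_2$-structures into a normal form. In Section 3 we fix the gauge and prove Theorem \ref{linear}. Section 4 contains the differential identities. In Section 5 we reduce the hypotheses of Theorems \ref{unstable} and \ref{stable} to sign conditions on $W$. These two theorems are proved in Sections 6 and 7.

\section{Invariant closed $G_2$-structures}

\subsection{Basics}
The torsion form $\tau$ of a closed $G_2$-structure $\varphi$ is the 2-form determined by $d*\varphi=\tau\wedge\varphi$. By [B] there hold
\begin{equation}\label{bryant}
\Delta_\varphi\varphi=d\tau,\qquad \tau\wedge*\varphi=0,\qquad \Scal=-\tfrac12|\tau|^2 .
\end{equation}

We recall the following facts from [CS] and [HN]. The group $Sp(2)$, respectively $SU(3)$, acts on $M$. The complement of the zero section is $(0,\infty)\times Z$, where $Z$ is the twistor space of $X$. There are invariant 2-forms $\omega_1$ (vertical) and $\omega_2$ (horizontal) and invariant 3-forms $\alpha,\beta$ on $Z$ such that
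\begin{equation}\label{structure}
d\omega_1=\tfrac12\alpha,\qquad d\omega_2=\alpha,\qquad d\beta=-2\omega_1\wedge\omega_2-\omega_2\wedge\omega_2 .
\end{equation}
(For $\mathbb{CP}^2$, our $\omega_2$ is the sum of the two horizontal forms in [HN].) For all $x,y>0$, the forms $\omega=x^2\omega_1+y^2\omega_2$ and $xy^2(\alpha+i\beta)$ define an $SU(3)$-structure with metric $x^2g_1+y^2g_X$. Here $g_1$ is the unit round metric along the fibers and $g_X$ is a fixed multiple of the standard metric of $X$. The forms $r^3\omega_1$ and $\Theta=r\omega_2$ extend smoothly to $M$.

If $x,y$ are positive functions of an arc length parameter $\rho$, then
\begin{equation}\label{ansatz}
\varphi=d\rho\wedge\omega+xy^2\alpha
\end{equation}
is a $G_2$-structure with metric $d\rho^2+x^2g_1+y^2g_X$ and with
$*\varphi=\frac12\omega\wedge\omega-xy^2d\rho\wedge\beta$. It is closed if and only if $(xy^2)_\rho=\frac12x^2+y^2$. In this case (\ref{structure}) and (\ref{bryant}) yield
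\begin{equation}\label{torsion}
\tau=h\,(y^2\omega_2-2x^2\omega_1),\qquad h=\frac{(y^2)_\rho-x}{y^2},\qquad \Scal=-3h^2 .
\end{equation}
The Haskins--Nordstr\"om shrinkers are the smooth $G_2$-structures on $M$ given by $x=\rho$ and $y^2=b^2+\rho^2/4$ with $b>0$.

\subsection{A normal form}
For a smooth even function $u(r)$ we set
\begin{equation}\label{normal}
B=ru+\frac{r^3}{12},\qquad Y=u+\frac{r^2}4,\qquad
\varphi_u=d\Big(\frac{r^3}3\,\omega_1+B\,\omega_2\Big).
\end{equation}
This is a smooth closed 3-form on $M$, and $\varphi_u=\varphi_0+d(u\Theta)$. By (\ref{structure}),
\[
\varphi_u=dr\wedge(r^2\omega_1+B_r\omega_2)+rY\alpha,\qquad B_r=Y+ru_r .
\]

\noindent{\bf Definition 2.1} The function $u$ is \emph{admissible} if $Y>0$ and $B_r>0$ on $[0,\infty)$. In this case we set
\begin{equation}\label{defs}
s=\frac{r^2}{Y},\qquad p=\frac{ru_r}{Y},\qquad \sigma=(1+p)^{-1/3},\qquad W=\frac{\sigma-1}{s}.
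\end{equation}

For admissible $u$, the form $\varphi_u$ is given by (\ref{ansatz}) with
\begin{equation}\label{xy}
x=r\sigma,\qquad y^2=Y/\sigma,\qquad d\rho=\sigma^{-2}dr .
\end{equation}
The constant $u=b^2$ gives the shrinker. Along the zero section $\varphi_u$ agrees with the shrinker $\varphi_{u(0)}$. Hence $\varphi_u$ is a $G_2$-structure on all of $M$, and the zero section has the metric $u(0)g_X$. Admissibility is what is meant by the first condition in Theorem \ref{unstable}(b).

Since $B(0)=0$ and $B_r>0$, we have $B>0$ for $r>0$. This means that
\begin{equation}\label{s6}
Y>r^2/6,\qquad 0\le s<6 .
\end{equation}
A fiber ball has volume $4\pi r^3/3$ and boundary area $4\pi r^2\sigma^2$, so $W$ is a weighted isoperimetric deficit. Since $p=su_r/r$, there holds
\begin{equation}\label{Wu}
W=\frac{u_r}{r}\cdot\frac{(1+p)^{-1/3}-1}{p}.
\end{equation}
Thus $W$ is a smooth even function with the sign of $-u_r$, and $W(0)=-u_{rr}(0)/3$.

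\section{The gauge fixed flow and its linearization}

\subsection{Gauge fixing}
We regard even functions of $r$ as radial functions of $z\in\R^N$, and write $\Delta_N=\p_r^2+\frac{N-1}r\p_r$.

\begin{lem}\label{gauge}
Let $u(\cdot,t)$ be admissible and satisfy
\begin{equation}\label{ueq}
u_t=3\sigma\Big(\frac{u_r}r-\frac12\Big)-\frac{3Y\sigma_r}{r}.
\end{equation}
Then $B_t=3hy^2$, and $\varphi=\varphi_u$ satisfies $\p_t\varphi=\Delta_\varphi\varphi+\mathcal L_\xi\varphi$ for the smooth vector field $\xi=\frac23\sigma^3Y^{-1}u_t\,r\p_r$. The equation (\ref{ueq}) is equivalent to
\begin{equation}\label{R5}
u_t=(1+p)^{-4/3}\Big(\Delta_5u+\frac{2|\nabla u|^2}{Y}-2p-\frac32\Big),\qquad p=\frac{z\cdot\nabla u}{Y}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{torsion}) and (\ref{xy}),
\[
hy^2=\sigma^2(Y/\sigma)_r-r\sigma=\sigma(u_r-r/2)-Y\sigma_r .
\]
Hence (\ref{ueq}) says that $B_t=ru_t=3hy^2$, and then $\xi=2hx^2r^{-2}\p_r$. Since $B_r/r^2=y^2/x^2$, we obtain
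$\xi\lrcorner\varphi=2h(x^2\omega_1+y^2\omega_2)$. Therefore $\tau+\xi\lrcorner\varphi=3hy^2\omega_2=B_t\omega_2$. Applying $d$ gives the equation for $\varphi$.

To obtain (\ref{R5}), substitute into (\ref{ueq}) the relations
\[
\sigma=\sigma^4(1+p),\qquad -3\sigma_r=\sigma^4p_r,\qquad Yp_r=ru_{rr}+u_r-p(u_r+r/2).\qedhere
\]
\end{proof}

The equation (\ref{R5}) is invariant under $u\mapsto\lambda^{-2}u(\lambda z,\lambda^2t)$. This corresponds to pulling back $\lambda^{-3}\varphi_u$ by the dilation $r\mapsto\lambda r$. We set $\mu(t)=u(0,t)$. Evaluating (\ref{R5}) at the origin gives
\begin{equation}\label{mu}
\mu'(t)=-\tfrac32-15\,W(0,t).
\end{equation}
We can also write (\ref{R5}) as a linear equation for $u+\frac32t$, namely
\begin{equation}\label{lin}
\big(\p_t-\sigma^4\Delta_5-\mathbf b\cdot\nabla\big)\big(u+\tfrac32t\big)=0,\qquad
\mathbf b=\frac{2\sigma^4\nabla u}{Y}+\frac{G(p)}{p}\,\frac zY,
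\end{equation}
where $G(p)=\frac32-(\frac32+2p)(1+p)^{-4/3}$. Note that $G(0)=G'(0)=0$.

\subsection{Short time solutions}
Throughout the paper, the initial function $u_0$ is admissible and constant for large $r$. Under the bounds
\begin{equation}\label{bounds}
|u|+|\nabla u|\le C,\qquad Y\ge C^{-1},\qquad 1+p\ge C^{-1},
\end{equation}
the quasilinear equation (\ref{R5}) is uniformly parabolic, and its coefficients have bounded derivatives of all orders with respect to $(z,u,\nabla u)$. We use the following standard consequences, cf.\ [LSU, Chapters IV--VI].
\begin{itemize}
\item[(P1)] There is a unique solution on a maximal interval $[0,T)$ such that, on each $[0,T']$ with $T'<T$, it has bounded derivatives and satisfies (\ref{bounds}) for some $C$. It is radial and depends continuously on $u_0$.
\item[(P2)] If (\ref{bounds}) holds on a parabolic cylinder, then all derivatives of $u$ are bounded on every smaller cylinder with the same final time. The bounds depend only on $C$ and the sizes of the cylinders.
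\item[(P3)] If $T<\infty$, then (\ref{bounds}) does not hold uniformly on $\R^5\times[0,T)$.
\end{itemize}
The maximum principle applied to (\ref{lin}) gives
\begin{equation}\label{C0}
\inf u_0\le u+\tfrac32t\le\sup u_0 .
\end{equation}
Since $\mu>0$, it follows that $T\le\frac23\sup u_0$.

Comparison with $Ce^{Ct-\sqrt{1+r^2}}$ shows that $u+\frac32t-u_0(\infty)$ decays exponentially in $r$, uniformly on $[0,T']$. By interpolation so do its derivatives. Hence $\varphi_u$ is complete with bounded curvature, and $\xi$ is bounded. Pulling back $\varphi_u$ by the flow of $-\xi$, we obtain a solution of (\ref{flow}) on $[0,T)$. This is the solution referred to in the Introduction.

\subsection{The linearization}
\begin{proof}[Proof of Theorem \ref{linear}]
Along the solution $u=1-\frac32t$ we have $\sigma=1$ and $\mathbf b=0$, and $u+\frac32t$ is constant. By (\ref{lin}), the linearized equation is $w_t=\Delta_5w$.

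Set $\theta=\frac23-t$ and $w=\theta f(z/\sqrt\theta,-\log\theta)$. Then $f$ evolves by the operator $\Delta_5-\frac12z\cdot\nabla+1$. On radial functions in $L^2(e^{-|z|^2/4}dz)$, its eigenfunctions are Laguerre polynomials in $|z|^2/4$ of degree $j\ge0$, with eigenvalues $1-j$. The case $j=0$ gives a constant $w$, which is a multiple of $u_t$.
\end{proof}

\noindent{\bf Remark} The neutral mode is $w=r^2-10\theta$. Integration by parts shows that $I(v)$ is a positive multiple of the component of $v$ along this mode.

\section{Differential identities}

Let $u$ be a solution as in Section 3. We use the notations
\[
D=r\p_r,\qquad \nu=\sigma^{-1},\qquad n=\nu^3=1+p,\qquad k=3-n-\tfrac s2 .
\]
By (\ref{defs}) and (\ref{ueq}) there hold
\begin{gather}
D\log Y=n-1+\tfrac s2=2-k,\qquad Ds=sk,\qquad Dk=3\nu^4D\sigma-\tfrac12sk,\label{first}\\
r^2\p_t\log Y=E,\qquad\text{where } E=3\sigma\big(n-1-\tfrac s2\big)-3D\sigma .\label{E}
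\end{gather}

\subsection{The equation for $\sigma$}

\begin{lem}\label{sigmalemma}
There holds
\begin{equation}\label{sigmaeq}
r^2\nu^4\sigma_t=D^2\sigma+(2n+s-1)D\sigma+(s-2)(1-n)\sigma .
\end{equation}
\end{lem}

\begin{proof}
We differentiate $n=1+D\log Y-\frac s2$ in time and use $s_t=-sE/r^2$. This gives
$r^2n_t=DE+(\frac s2-2)E$. Since $\sigma Dn=-3nD\sigma$, we have
\[
DE=-3D^2\sigma-3\big(2n+1+\tfrac s2\big)D\sigma-\tfrac32\sigma sk .
\]
Moreover, $\frac12sk-(\frac s2-2)(n-1-\frac s2)=(s-2)(1-n)$. Hence $r^2n_t$ equals $-3$ times the right hand side of (\ref{sigmaeq}). Finally, $n_t=-3\nu^4\sigma_t$.
\end{proof}

\begin{lem}\label{xbound}
Set $L_0=\sup r^3|\sigma^3-1|$ at $t=0$. Then $r^3|\sigma^3-1|\le L_0$ for all $t<T$.
\end{lem}

\begin{proof}
For a constant $m_0$, the function $\bar\sigma=(1+m_0r^{-3})^{1/3}$ satisfies, with $\bar n=\bar\sigma^{-3}$,
\[
D\bar\sigma=-(1-\bar n)\bar\sigma,\qquad D^2\bar\sigma=(1-\bar n)(1+2\bar n)\bar\sigma .
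\]
Hence the right hand side of (\ref{sigmaeq}) vanishes for $\bar\sigma$, whatever the value of $s$.

Set $m=r^3(\sigma^3-1)$ and consider a point with $r>0$ and $m_r=0$. Let $m_0$ be the value of $m$ there. Then $\sigma$ and $\bar\sigma$ agree to first order in $r$, so that $\sigma_t=\sigma^4(\sigma-\bar\sigma)_{rr}$. In other words, $m_t=\sigma^4m_{rr}$ at this point. Since $m$ vanishes at $r=0$ and decays at infinity, the maximum principle yields the claim.
\end{proof}

We note a consequence. If $\sigma\ge\frac12$ on a region $\{r\ge r_1\}\times[t_1,T)$ with $r_1>0$, then $|p|\le8L_0r^{-3}$ there. By (\ref{s6}), (\ref{C0}) and Lemma \ref{xbound}, the bounds (\ref{bounds}) then hold on this region.

\subsection{The equation for $W$}
We introduce the operator
\[
\cH=r^2\nu^4\p_t-D^2-5D=r^2\nu^4\big(\p_t-\sigma^4\Delta_7\big)
\]
and the polynomial $P(\nu)=2+3\nu+3\nu^2+2\nu^3+\nu^4$.

\begin{lem}\label{Wlemma}
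There holds $\cH W=\mathcal BW$, where
\begin{equation}\label{calB}
\mathcal B=2(1-\nu)^2P(\nu)+s\nu(1-\nu)(1+2\nu).
\end{equation}
Equivalently,
\begin{equation}\label{Weq}
W_t=\sigma^4\Delta_7W+\frac{r^2\sigma^2}{Y^2}\,\big(1+2\nu+2WP(\nu)\big)\,W^2 .
\end{equation}
\end{lem}

\begin{proof}
From $\sigma=1+sW$ we obtain
\begin{gather*}
r^2\sigma_t=s(r^2W_t-EW),\qquad D\sigma=s(DW+kW),\\
D^2\sigma=s\big(D^2W+2kDW+(k^2+Dk)W\big),
\end{gather*}
and $(1-n)\sigma=sW(1+\nu+\nu^2)$. We insert these into (\ref{sigmaeq}) and divide by $s$. The coefficient of $DW$ is $2k+2n+s-1=5$. Hence $\cH W=\mathcal BW$ with
\[
\mathcal B=\nu^4E+Dk+k(k+2n+s-1)+(s-2)(1+\nu+\nu^2).
\]
By (\ref{first}) and (\ref{E}), the terms containing $D\sigma$ cancel. Since $k+2n+\frac s2-1=2+n$, we are left with
\begin{align*}
\mathcal B&=3n\big(n-1-\tfrac s2\big)+k(2+n)+(s-2)(1+\nu+\nu^2)\\
&=2(2-\nu-\nu^2-\nu^3+\nu^6)+s(\nu+\nu^2-2\nu^3).
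\end{align*}
This factors as in (\ref{calB}). Finally, (\ref{Weq}) follows from $1-\nu=sW\nu$. It holds at $r=0$ by continuity.
\end{proof}

\begin{lem}\label{Ylemma}
There hold
\begin{align}
\cH\log Y&=(1-n)(5-3n)-(4+n)s+\tfrac14s^2,\label{HY}\\
\cH s&=-s\,(10+k^2+\cH\log Y).\label{Hs}
\end{align}
\end{lem}

\begin{proof}
By (\ref{first}) and (\ref{E}),
\[
\cH\log Y=\nu^4E+Dk-5(2-k)=3n\big(n-1-\tfrac s2\big)-\tfrac12sk-5\big(n-1+\tfrac s2\big),
\]
which is (\ref{HY}). Next, $\cH\log s=-10-\cH\log Y$ and $\cH s=s(\cH\log s-k^2)$.
\end{proof}

\section{Solutions of positive and negative type}

\noindent{\bf Definition 5.1} Let $r_0>0$, $0\le t_0<T$ and $Q=\{r\le r_0\}\times[t_0,T)$. Let $\p Q$ denote the part of $Q$ where $r=r_0$ or $t=t_0$. Assume that $\sigma\ge\frac12$ for $r\ge r_0$. We say that the solution is of \emph{positive type} (on $Q$) if $W\ge c_0$ on $\p Q$ for some $c_0>0$. It is of \emph{negative type} if $-\frac1{100}\le W\le-c_0$ on $\p Q$ for some $c_0>0$.

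\medskip
We can read (\ref{Weq}) as a linear equation for $W$ on $\R^7$, whose coefficients are bounded on each $[0,T']$. Hence $W$ keeps its sign throughout $Q$.

\begin{lem}\label{types}
The solutions in Theorem \ref{unstable} are of positive type. The solutions in Theorem \ref{stable} are of negative type.
\end{lem}

\begin{proof}
First consider case (b) of Theorem \ref{unstable}. At $t=0$ we have $W\ge0$ and $W\not\equiv0$. Hence $W>0$ for $0<t<T$, and $\sigma\ge1$. By the remark after Lemma \ref{xbound} and (P2), the solution extends smoothly to $t=T$ on $\{r>0\}$. The strong maximum principle gives $W(1,T)>0$. So we can take $r_0=1$ and $t_0=T/2$.

Next let $u_0=1+\epsilon v$ with $I(v)\ne0$. Let $w$ solve $w_t=\Delta_5w$ with initial value $v$. Then $\overline W=-w_r/(3r)$ solves the heat equation on $\R^7$. By the heat kernel formula, the number $2a=\overline W(0,\frac23)$ is a negative multiple of $I(v)$. Choose $r_0\in(0,\frac13)$ such that
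\begin{equation}\label{close1}
|\overline W-2a|\le|a|/3\qquad\text{for } r\le r_0,\ |t-\tfrac23|\le r_0 .
\end{equation}

We have $L_0=O(\epsilon)$. So for small $\epsilon$, Lemma \ref{xbound} gives $\sigma\ge\frac12$ on $\{r\ge r_0/4\}$, and (\ref{bounds}) holds there with a constant independent of $\epsilon$. The function $w^\epsilon=(u-1+\frac32t)/\epsilon$ is bounded by $\sup|v|$ and solves (\ref{lin}). By (P2) and linear interior estimates, its derivatives near $r=r_0$ are bounded for $\frac13\le t<T$, uniformly in $\epsilon$. On account of (\ref{Wu}) we infer
\begin{equation}\label{close2}
|\p_tW(r_0,t)|\le C_0\epsilon\qquad\text{for }\tfrac13\le t<T,
\end{equation}
with $C_0$ independent of $\epsilon$.

Now fix $t_0\in[\frac23-r_0,\frac23)$ with $2C_0(\frac23-t_0)\le|a|/3$. By (P1), we have $T>t_0$ for small $\epsilon$, and $u\to1-\frac32t$ smoothly on $[0,t_0]$ as $\epsilon\to0$. Then (\ref{lin}) shows that $w^\epsilon\to w$ smoothly, and hence $W/\epsilon\to\overline W$ at time $t_0$. By (\ref{C0}), we also have $T-t_0\le2(\frac23-t_0)$ for small $\epsilon$. Combining these facts with (\ref{close1}) and (\ref{close2}), we arrive at $|W/\epsilon-2a|\le|a|$ on $\p Q$. The claims follow.
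\end{proof}

\section{Type II singularities}

In this section the solution is of positive type. On $Q$ we then have $W>0$, $\sigma\ge1$ and $u_r\le0$. The reaction term in (\ref{Weq}) is nonnegative, and therefore
\begin{equation}\label{c0}
W\ge c_0\quad\text{on }Q .
\end{equation}
By the remark after Lemma \ref{xbound}, the bounds (\ref{bounds}) hold on $\{r\ge r_1\}\times[t_0,T)$ for every $r_1>0$. Thus $u$ extends smoothly to $t=T$ on $\{r>0\}$. The constants $c,C>0$ below may depend on the solution.

\subsection{The singular time}

\begin{lem}\label{infY}
There holds $\inf_QY=0$.
\end{lem}

\begin{proof}
Assume $Y\ge c$ on $Q$. Choose $r_1\le r_0$ such that $s\le2$ for $r\le r_1$. In this region the last term of (\ref{sigmaeq}) is nonpositive. Moreover, $\sigma=1$ at $r=0$, and $\sigma$ is bounded for $r\ge r_1$. By the maximum principle, $\sigma$ is bounded on $Q$.

Next consider the smooth even function $f=(\sigma-1)/r^2>0$. By (\ref{sigmaeq}),
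\[
\nu^4f_t=f_{rr}+(2n+s+4)\frac{f_r}r+\frac f{r^2}\Big(s(3+\nu+\nu^2)-2\nu(1-\nu)(1+2\nu)\Big).
\]
Since $1-\nu=r^2f\nu$, the last term is at most $f(5/Y-2\nu^2f)$. This is negative for large $f$. At a spatial maximum we have $f_{rr}\le0$ and $f_r/r\le0$, also if $r=0$. Hence $f$ is bounded on $Q$.

It follows that $|u_r|=|p|Y/r\le3frY$ is bounded. Thus (\ref{bounds}) holds everywhere, contradicting (P3).
\end{proof}

\subsection{Growth of $W$}
In the next two lemmas we use the solution's own scale $Y$, rather than the time, to build barriers. Note that $\cH/s=Y\nu^4(\p_t-\sigma^4\Delta_7)$ is regular at $r=0$. So inequalities for $\cH/s$ extend to $r=0$ by continuity.

\begin{lem}\label{growth1}
For each $K>c_0$ there is a $Y_1>0$ such that $W>K$ at all points of $Q$ with $Y<Y_1$.
\end{lem}

\begin{proof}
Set $\ell=s-\log Y$. Since $n\le1$, the formula (\ref{HY}) gives $\cH\log Y\ge-5s$. Using (\ref{Hs}) we deduce
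\begin{equation}\label{Hl}
-\cH\ell=(1+s)\cH\log Y+s(10+k^2)\ge5s(1-s).
\end{equation}
At points where $W\le3K$ we have $1-n\le3sW\le9Ks$ and $|k|\le3$. By (\ref{first}), (\ref{calB}) and (\ref{c0}) it follows that at such points
\begin{equation}\label{Bl}
|D\ell|\le(9K+4)s,\qquad \mathcal B\ge s^2W\nu^2\ge\kappa s^2,\qquad\text{where }\kappa=\frac{c_0}{(1+18K)^2}.
\end{equation}

Choose $\delta>0$ with $\delta(5+(9K+4)^2)\le\kappa$. The function $\ell$ is bounded above on $\p Q$. By stretching and translating a fixed profile, we find a smooth function $A$ on $\R$ such that
\[
0<A'\le\delta,\qquad|A''|\le\delta,\qquad A(+\infty)=\log(2K),\qquad A(\ell)<\log c_0\ \text{ on }\p Q .
\]
We claim that $F=\log W-A(\ell)$ is positive on $Q$. Otherwise it has a first zero, which is not in $\p Q$, and at which $\cH F/s\le0$. Near this point $W\le3K$. Hence (\ref{Hl}) and (\ref{Bl}) yield
\[
\cH F=\mathcal B+(D\log W)^2-A'\cH\ell+A''(D\ell)^2\ge5A's,
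\]
which is a contradiction. Thus $\log W>A(\ell)\ge A(-\log Y)$, and the lemma follows.
\end{proof}

\begin{lem}\label{growth2}
There is an $L>0$ such that $W\ge LY^{-1/2}$ on $Q$.
\end{lem}

\begin{proof}
Set $F=\log W+\frac12\log Y$, so that
\[
\cH F=\mathcal B+(D\log W)^2+\tfrac12\cH\log Y .
\]
We claim that there is a universal $K\ge12$ such that $\cH F/s>0$ at every spatial critical point of $F$ with $W>K$.

Assume first that $s\le\frac14$. By (\ref{HY}), and since $W>12$,
\[
\cH F\ge1-n-\tfrac52s\ge1-\nu-\tfrac52s=s\Big(\frac{W}{1+sW}-\frac52\Big)\ge\frac s2 .
\]
Assume next that $\frac14\le s<6$. Then $0<\nu<4/K$. At a critical point we have $D\log W=-\frac12(n-1+\frac s2)$. Hence $\cH F$ is a polynomial in $\nu$ and $s$, and (\ref{calB}) and (\ref{HY}) give
\begin{align*}
\cH F&=4+(s-2)\nu+\tfrac1{16}(s-2)^2+\tfrac12\big(5-4s+\tfrac14s^2\big)+O(\nu^2)\\
&=\tfrac3{16}(6-s)^2+(s-2)\nu+O(\nu^2).
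\end{align*}
For small $\nu$ this is positive, because of the first term if $s\le3$ and because of the second if $s\ge3$. This proves the claim.

Now $F$ is bounded below on $\p Q$. By (\ref{c0}) and Lemma \ref{growth1}, it is also bounded below on $Q\cap\{W\le K\}$. By the claim, the minimum of $F$ over $Q\cap\{t\le T'\}$ is attained in one of these two sets, for every $T'<T$. Hence $F$ is bounded below on $Q$.
\end{proof}

\subsection{The rate of blow-up}
\begin{proof}[Proof of Theorem \ref{unstable}]
By Lemma \ref{types}, the solution is of positive type. We divide the argument into three steps.

\smallskip
1) By Lemma \ref{infY} and (\ref{s6}), there are points $(r_j,t_j)\to(0,T)$ with $u(r_j,t_j)\to0$. Since $u_r\le0$ on $Q$, we infer $u(r,T)\le0$ for $0<r\le r_0$. By (\ref{c0}), the function $u(\cdot,T)$ is strictly decreasing, and hence negative. Consequently, for $t$ near $T$, the function $u(\cdot,t)$ has a unique zero $r_*(t)$ in $(0,r_0)$. It depends continuously on $t$, and $r_*(t)\to0$ as $t\to T$.

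Set $V=rY$. For $r_*(t)\le r\le r_0$ we have $Y\le r^2/4$ and $s\ge4$. Lemma \ref{growth2} then gives $x=r\sigma\ge rsW\ge8L$, while Lemma \ref{xbound} bounds $x$ from above. Thus
\begin{equation}\label{outer}
8L\le x\le C_1,\qquad \frac{r^3}6<V\le\frac{r^3}4\qquad\text{for } r_*(t)\le r\le r_0 .
\end{equation}
In this region $B_r=Yr^3x^{-3}\le Cr^5$. Since $B(r_*,t)=r_*^3/12\to0$, we obtain
\begin{equation}\label{BT}
B(r,T)\le Cr^6\qquad\text{for }0<r\le r_0 .
\end{equation}

\smallskip
2) We have $Vx=r^2Y\sigma$. Hence (\ref{ueq}) can be written as
\begin{equation}\label{cons}
r^2B_t=-3(Vx)_r+6V\sigma^{-2}.
\end{equation}
For $t$ near $T$, let $R=r_*(t')$ be the maximum of $r_*$ on $[t,T)$. Set
$J=\int_0^{2R}r^2B\,dr$. By (\ref{cons}) and (\ref{outer}), there holds $J'\ge-CR^3$ on $[t',T)$.

Since $B$ is increasing in $r$, we have $J(t')\ge\frac7{36}R^6$. For the same reason, (\ref{BT}) implies $\limsup J\le CR^9$ as the time tends to $T$. Therefore
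\[
\tfrac7{36}R^6\le CR^3(T-t)+CR^9 .
\]
As $R\to0$ for $t\to T$, we conclude that for $t$ near $T$
\begin{equation}\label{rstar}
r_*(t)^3\le C(T-t).
\end{equation}

\smallskip
3) Fix $\Lambda>1$ with $4L\Lambda^3\ge\frac34C_1+2$, and write $r_*=r_*(t)$. We integrate (\ref{cons}) and use (\ref{outer}) and $\sigma\ge1$. For $t$ near $T$ this yields
\[
\int_{r_*}^{\Lambda r_*}r^2B_t\,dr\le-4L\Lambda^3r_*^3+\tfrac34C_1r_*^3+\tfrac38\Lambda^4r_*^4\le-r_*^3 .
\]
Hence $|B_t|\ge c$ at some point of $[r_*,\Lambda r_*]$. At this point $y^2=V/x\le Cr_*^3$. Since $B_t=3hy^2$, the estimate (\ref{rstar}) gives $|h|\ge c/(T-t)$. Now (\ref{rate}) follows from $\Scal=-3h^2$.

Finally, $I$ is a nonzero linear functional, so there are functions $v$ with $I(v)<0$. The corresponding perturbations $\epsilon\,d(v\Theta)$ are exact, have a fixed compact support, and tend to zero smoothly. Thus the shrinker is not dynamically stable.
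\end{proof}

\noindent{\bf Remark} By (\ref{outer}), at time $T$ the radius $x$ of the fiber spheres stays bounded below as $r\to0$, whereas $y\to0$. By (\ref{mu}) and Lemma \ref{growth2} we also have $\mu'\le-15L\mu^{-1/2}$, and hence $\mu\ge c(T-t)^{2/3}$. So the zero section becomes infinitely large on the scale of the shrinker.

\section{Convergence to the shrinker}

In this section the solution is of negative type. We set $U=-W$, $\theta=T-t$ and $\zeta=r^2/\theta$.

\subsection{The Type I bound}

\begin{lem}\label{typeI}
On $Q$ there hold
\begin{equation}\label{small}
0<U\le\tfrac1{100},\qquad 0.96\le\sigma\le1,\qquad 0\le u_r\le4rU,\qquad\theta\le\mu\le\tfrac32\theta .
\end{equation}
Moreover, $U_t=\sigma^4\Delta_7U-qU^2/\theta$, where
\begin{equation}\label{q}
\frac{\zeta}{2(1+\zeta)^2}\le q\le3 .
\end{equation}
The singularity is of Type I.
\end{lem}

\begin{proof}
Since $U>0$, we have $u\ge\mu>0$ and hence $s<4$. Thus $1-4U\le\sigma\le1$. Wherever $U\le\frac1{50}$, we have $P(\nu)\le13$ and so $1+2\nu-2UP(\nu)>0$. By (\ref{Weq}) and the maximum principle, the bound $U\le\frac1{100}$ is preserved.

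It follows that $p=(1-sU)^{-3}-1\le4sU$, which is the bound for $u_r$. By (\ref{mu}), $-\frac32\le\mu'\le-1$. If $\mu$ had a positive limit at $T$, then (\ref{bounds}) would hold everywhere, contradicting (P3). Hence $\mu\to0$, and (\ref{small}) is proved.

We now have
\[
\theta(1+\zeta/4)\le Y\le\tfrac32\theta(1+\zeta),\qquad 2\le\sigma^2\big(1+2\nu-2UP(\nu)\big)\le3 .
\]
Inserting these bounds into (\ref{Weq}) gives (\ref{q}).

Finally, consider a point with $r\le r_0/2$ and $t$ near $T$, and rescale parabolically by $\lambda=(r^2+\theta)^{1/2}$. By (\ref{small}), the rescaled solution satisfies (\ref{bounds}), with a uniform constant, on a backward cylinder of fixed size about this point. Hence (P2) gives $|Rm|\le C\lambda^{-2}\le C/\theta$. For $r\ge r_0/2$, the curvature is bounded by (P2) and the remark after Lemma \ref{xbound}.
\end{proof}

\subsection{Logarithmic decay}

\begin{lem}\label{loglemma}
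There are constants $c,C>0$ such that for $r\le r_0$ and $t$ near $T$
\[
U(r,t)\le\frac{C(1+\zeta)^2}{|\log\theta|},\qquad U(0,t)\ge\frac{c}{|\log\theta|}.
\]
\end{lem}

\begin{proof}
We shall use the formulas $\theta\zeta_t=\zeta$, $\theta\Delta_7\zeta=14$ and $\theta\Delta_7(\zeta-1)^2=36\zeta-28$.

\smallskip
1) Let $\delta\in(0,1)$ be a small universal constant, to be fixed below. Let $a(t)$ solve $\theta a'=-\delta a^2$ with $a(t_1)=\frac1{50}$, and set
\[
U_+=a+\delta a^2(\zeta-1)^2 .
\]
The ratio $a/\theta$ is increasing. So if $t_1$ is close enough to $T$, then $U_+>\frac1{100}$ both at $t=t_1$ and on $\{r=r_0,\ t\ge t_1\}$.

Suppose that $U=U_+$ for the first time at some point. There we have $U_t\ge\p_tU_+$, $\Delta_7U\le\Delta_7U_+$ and $U\ge a$. Hence
\begin{align*}
qa^2&\le\sigma^4\theta\Delta_7U_+-\theta\p_tU_+\\
&=\delta a^2\big(\sigma^4(36\zeta-28)+1+2\delta a(\zeta-1)^2-2\zeta(\zeta-1)\big)\\
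&\le\delta a^2\big(\sigma^4(36\zeta-28)+2-\zeta^2\big).
\end{align*}
Since $\frac12\le\sigma^4\le1$, the last expression is negative for $\zeta\le\frac12$ and for $\zeta\ge36$. For $\frac12\le\zeta\le36$, the inequality contradicts (\ref{q}) if $\delta$ is small. Thus $U<U_+$. As $a$ is comparable to $1/|\log\theta|$, the first estimate follows.

\smallskip
2) Now let $a(t)$ solve $\theta a'=-20a^2$ with $a(t_0)=c_0/2$, and set $U_-=a-a^2\zeta$. Then $U_-<U$ on $\p Q$. Since $a\le\frac1{200}$, we have
\[
\theta\p_tU_-=-20a^2-a^2\zeta(1-40a)\le-20a^2 .
\]
At a first point where $U=U_-$ we would have $0<U\le a$, and hence
\[
\theta\p_tU_-\ge\theta U_t\ge\sigma^4\theta\Delta_7U_--3a^2\ge-17a^2 .
\]
This is impossible. Therefore $U(0,t)>a(t)$, which gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By Lemma \ref{types}, the solution is of negative type, so Lemma \ref{typeI} gives the Type I bound. Integrating (\ref{mu}) we obtain
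\[
\tfrac32\theta-\mu(t)=15\int_t^TU(0,t')\,dt' .
\]
Together with Lemma \ref{loglemma} this yields (\ref{lograte}).

By (\ref{small}) and Lemma \ref{loglemma}, the functions $\theta^{-1}u(\sqrt\theta\,z,t)$ converge to $\frac32$ locally uniformly in $z$. By (P2), the convergence is smooth. Hence the pullbacks of $\theta^{-3/2}\varphi_{u(t)}$ by the dilations $r\mapsto\sqrt\theta\,r$ converge smoothly on compact sets to $\varphi_{3/2}$.
\end{proof}

\end{document}
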